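# How to Compute Reconstruction Thresholds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an algorithm that computes the reconstruction threshold of any finite-alphabet broadcast process on a regular, bounded-offspring or Poisson Galton–Watson tree or hypertree. For a fixed model, accuracy $\varepsilon$ is reached in time polynomial in $1/\varepsilon$. The threshold is defined by a recursion on channels whose output alphabets grow without bound. Following the Tal–Vardy construction of polar codes, we replace each channel by a small upgraded or degraded one. The difficulty is that the recursion has infinite depth and can amplify errors. We show that all of the accumulated error is paid for by one small change of the noise parameter. It follows that messages with $\mathrm{poly}(1/\varepsilon)$ values suffice to reconstruct at distance $\varepsilon$ above the threshold, and that information is lost within depth $\mathrm{poly}(1/\varepsilon)$ at distance $\varepsilon$ below it. We also show that the clustering threshold of random graph coloring, defined by tree reconstruction, is computable in time polynomial in $1/\varepsilon$.

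**Index terms:** broadcasting on trees, channel degrading and upgrading, less noisy channels, reconstruction threshold.

## I. Introduction

A random symbol is placed at the root of a tree and passed, with noise, from each vertex to its children. The *reconstruction problem* asks whether the symbols at depth $n$ retain information about the root as $n\to\infty$. Kesten and Stigum [1] gave a sufficient condition in terms of a second eigenvalue. Their condition is also necessary for the binary symmetric channel [2], [3] and in several other cases [5]–[7], but not in general [4], [5]. The threshold matters in phylogenetic inference [8], marks the clustering transition of random constraint satisfaction problems [9], [10], and has recently appeared in the analysis of quantum algorithms [11].

The threshold is given by an explicit recursion, but evaluating it is another matter. The standard tool is population dynamics [9], a simulation with no error guarantee. Bhatnagar and Maneva [12] discretized the recursion so as to prove non-reconstruction in particular instances. Gu, Roozbehani and Polyanskiy [13] and Gu [7] obtained rigorous bounds for symmetric binary models by quantizing in the less noisy order. In the other direction, Sly and Zhang [14] proved reconstruction for colorings by constructing a distribution that the recursion improves. To our knowledge, no such method has been shown to converge to the threshold of a general model, and it was not known whether the threshold is a computable number.

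Our starting point is the idea of Tal and Vardy [15]. After each step of a channel recursion, one replaces the channel by an upgraded or degraded version with a small output alphabet. Later steps preserve the comparison, so the result is a rigorous bound. For polar codes there are logarithmically many steps, and conservation of capacity makes the losses add up. Here there is no conservation law, and no bound on the number of steps is given. An error can be multiplied by the branching number at every level, and the recursion can linger near a false fixed point. The aim of this paper is to overcome these two problems.

Our models have a parameter $\theta\in[0,1]$. Each child keeps the symbol it receives with probability $\theta$, and otherwise draws a fresh one. Reconstruction is possible above a threshold $\theta^*$ and impossible below it. Section II gives the definitions.

**Example 1.** In the ferromagnetic Potts model each child receives its parent's symbol, and fresh symbols are uniform. With five symbols on the binary tree, the Kesten–Stigum bound is $\theta^*\le 2^{-1/2}\approx0.7071$. The inequality is strict [5], and simulation suggests $\theta^*\approx0.7065$ [9]. $\square$

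**Example 2.** In the $q$-coloring model each child receives a uniform color different from its parent's. Take $\theta=1$ and a Poisson$(\mu)$ number of children. The critical mean $\mu^*$ is the clustering threshold of [10]. Simulation suggests $\mu^*\approx8.35$ for $q=4$ and $\mu^*\approx12.84$ for $q=5$ [16]. $\square$

Our main result is the following.

**Theorem 1.** *There is an algorithm that, given a model with rational parameters and $\varepsilon>0$, returns a number within $\varepsilon$ of $\theta^*$. For each fixed model, its running time is polynomial in $1/\varepsilon$.*

The proof also describes both sides of the threshold. Let $J_n(\theta)$ be the $\chi^2$-information that depth $n$ carries about the root. In a *recursive decoder*, each leaf sends a possibly randomized function of its symbol. Every other vertex sends a function of its children's messages, and this function may depend on the level.

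**Theorem 2.** *For every model there is a constant $C$ such that the following hold for $0<\varepsilon\le1/2$.*

1. *If $\theta\le\theta^*-\varepsilon$, then $J_n(\theta)\le3q\exp(-\varepsilon^Cn)$ for all $n$, where $q$ is the alphabet size.*
2. *If $\theta\ge\theta^*+\varepsilon$, there is a recursive decoder with at most $\varepsilon^{-C}$ message values whose final message has $\chi^2$-information at least $\varepsilon^C$ about the root, at every depth.*

For the binary symmetric channel, part 2 is due to Jain, Koehler, Liu and Mossel [17]. Theorem 2 covers all models, including those that reconstruct below the Kesten–Stigum bound. We can also compute thresholds in the degree.

**Theorem 3.** *Fix a rational transition matrix $M$ that either (i) has positive entries and a nonzero second eigenvalue, or (ii) is the $q$-coloring matrix with $q\ge3$. The critical mean $\mu^*$ for broadcasting with $M$ on Poisson trees can be computed within $\varepsilon$ in time polynomial in $1/\varepsilon$.*

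These theorems have limits. They do not decide reconstruction exactly at the threshold. The exponents depend on the model and are large, and we report no numerical values. In part (ii) of Theorem 3, the algorithm uses constants that depend on $q$, whose existence we prove without computing them. Other matrices with zero entries are covered by Theorem 1 but not by Theorem 3.

Section II sets up the recursion. Section III introduces two channel orders and shows how extra noise absorbs an approximation error. Section IV describes the algorithms, and Section V supplies their quantizers. Section VI proves Theorems 1 and 2, and Section VII proves Theorem 3.

## II. Broadcasting on Trees

A *model* consists of the following data:

- a distribution $\pi$ with full support on $[q]$, where $q\ge2$;
- a kernel $B(x_1,\dots,x_r\mid x)$, symmetric in $x_1,\dots,x_r$, whose one-coordinate marginal $M$ satisfies $\pi M=\pi$;
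- the law of a count $N$ with positive mean, which is either finitely supported or Poisson.

The root symbol has law $\pi$. Each vertex has an independent number $N$ of *broods*, each with $r$ children. If the vertex carries $x$, its broods are drawn independently from $B(\cdot|x)$. Then each child's symbol is independently kept with probability $\theta$, and otherwise redrawn from $\pi$. Ordinary trees are the case $r=1$. Let $d=r\,\mathbb EN$.

The letters $C$ and $c$ denote large and small positive constants that depend only on the model and may change between occurrences. For Poisson $N$, they are uniform when the mean stays in a compact subset of $(0,\infty)$. Small parameters such as $\varepsilon$ are at most $1/2$, so constant factors can be absorbed into their powers.

Functions on $[q]$ carry the inner product and norm of $L^2(\pi)$. For a signed measure $p$, we write $p\cdot f=\sum_xp(x)f(x)$.

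Let $W$ be a channel with input $[q]$. Draw the input from $\pi$, let $y$ be the output, and put
$$\ell(x)=\frac{W(y|x)}{\sum_{x'}\pi(x')W(y|x')},\qquad \xi=\ell-\mathbf 1 .$$
We identify $W$ with the law of $\xi$. This law has mean zero and lives on the simplex $\{\xi\ge-1,\ \langle\xi,\mathbf 1\rangle=0\}$. Conversely, a nonnegative vector function $L$ on a measure space with $\int L=\mathbf 1$ defines a channel, in which $L(x)$ is the output density under input $x$. For this channel,
$$\mathbb E\,g(\xi)=\int\bar L\;g(L/\bar L-\mathbf 1),\qquad\text{where }\bar L=\langle L,\mathbf 1\rangle. \tag{1}$$

Let $\Sigma(W)$ be the covariance operator of $\xi$ on mean-zero functions. The $\chi^2$-information is
$$J(W)=\operatorname{Tr}\Sigma(W)=\mathbb E\|\xi\|^2\le q-1 .$$
The perfect channel $\mathrm{Id}$ has $\Sigma=I$.

Let $\Lambda_\theta W$ be $W$ preceded by the redrawing step. This replaces $\xi$ by $\theta\xi$. Let $\mathcal BV$ be the channel that generates the broods of a vertex, passes each child through an independent copy of $V$, and outputs $N$ and the results. Put $\Phi_\theta=\mathcal B\Lambda_\theta$. The channel from the root to the tree and its symbols at depth $n$ is
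$$W_n=\Phi_\theta^{\,n}(\mathrm{Id}).$$

We write $J_n(\theta)=J(W_n)$. *Reconstruction is possible* if $\inf_nJ_n(\theta)>0$. The threshold $\theta^*$ is the infimum of such $\theta$, or $1$ if there are none.

Let $\lambda$ be the spectral radius of $M$ on mean-zero functions, and put $\rho=\sqrt d\,\theta\lambda$. The next lemma is a quantitative form of the known behavior near the useless channel [1], [5], [18]. We prove it in Appendix A.

**Lemma 4.**

1. *If $\rho^2\le1-\varepsilon$ and $J(W)\le\varepsilon^C$, then $J(\Phi_\theta^{\,n}W)\le\exp(-\varepsilon^Cn)$ for all $n$.*
2. *If $\rho^2\ge1+\varepsilon$, then $J_n(\theta)\ge c\varepsilon$ for all $n$.*

## III. Channel Comparison

Write $W'\preccurlyeq W$ if $W'$ can be obtained by processing the output of $W$. Then $W'$ is *degraded* with respect to $W$, and $W$ is *upgraded* with respect to $W'$.

Write $W'\preccurlyeq_{\rm ln}W$ if $W$ is *less noisy* than $W'$ [19]. This means that $I(U;Y')\le I(U;Y)$ for every variable $U$ jointly distributed with the input, where $Y$ and $Y'$ are the two outputs. For a prior $p$ with full support and a signed measure $\Delta$ of total mass zero, define
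$$G_p(W)[\Delta]=\mathbb E\,\frac{(\Delta\cdot\xi)^2}{1+p\cdot\xi}.$$
Finally, let $\operatorname{dist}(W,W')$ be the Wasserstein-1 distance between the two laws of $\xi$.

The following facts are standard; for part 3 see [20], [21].

**Lemma 5.**

1. *If $W'\preccurlyeq W$, then $W'\preccurlyeq_{\rm ln}W$ and $\operatorname{dist}(W,W')^2\le J(W)-J(W')$.*
2. *Both orders are preserved by a fixed kernel applied to the input, by products of channels, and by mixtures in which the receiver learns the component. In particular, they are preserved by $\Lambda_\theta$ and $\mathcal B$. Also, $\Lambda_\theta W\preccurlyeq\Lambda_{\theta'}W$ for $\theta\le\theta'$.*
3. *$W'\preccurlyeq_{\rm ln}W$ if and only if $G_p(W')[\Delta]\le G_p(W)[\Delta]$ for all $p$ and $\Delta$. In that case $\Sigma(W')\le\Sigma(W)$.*
4. *Channels defined by $L$ and $L'$ on the same space are at distance at most $C\int\|L-L'\|$. The maps $\Sigma$ and $\Phi_\theta$ are $C$-Lipschitz. So is combining a channel with a fixed, conditionally independent observation of the same input.*

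*Proof.* 1) The first claim is data processing. Under the natural coupling $\xi'=\mathbb E[\xi\mid y']$, so $\mathbb E\|\xi-\xi'\|^2=J(W)-J(W')$.

2) Only products in the less noisy order need comment. Write $I(U;Y_1Y_2)=I(U;Y_2)+I(U;Y_1|Y_2)$, and replace the first channel conditionally on $Y_2$. Then treat the second channel in the same way. For the last claim, replace the output, with probability $1-\theta/\theta'$, by an independent output whose input has law $\pi$.

3) Let $I(p,W)$ be the mutual information under prior $p$, in nats. Then $I(U;Y)=I(\mathbb Ep_U,W)-\mathbb E\,I(p_U,W)$, where $p_U$ is the conditional law of the input. So the order says that $I(\cdot,W)-I(\cdot,W')$ is concave. The Hessian of $I(\cdot,W)$ is $-G_p(W)$. Taking $p=\pi$ gives the claim on $\Sigma$.

4) If $g$ is $1$-Lipschitz and $g(0)=0$, the integrand of (1) is $C$-Lipschitz in $L$. This proves the first claim. The entries of $\Sigma$ are means of Lipschitz functions.

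Given $N$, the channel $\Phi_\theta W$ is defined by
$$L(x)=\mathbb E\Big[\prod_{i=1}^{rN}\big(1+\theta\xi_i(x_i)\big)\ \Big|\ x\Big]. \tag{2}$$
Here the $\xi_i$ are independent with law $W$, and the expectation is only over the symbols $x_i$ drawn from $B$. Replace one $\xi_i$ at a time by an optimally coupled $\xi_i'$. The other factors are nonnegative with mean one, so each replacement changes $L$ by at most $C\operatorname{dist}(W,W')$ in mean. The last claim is proved in the same way. ∎

Hence $W_{n+1}\preccurlyeq W_n$, and $J_n(\theta)$ increases with $\theta$. For Poisson $N$ it also increases with the mean, by thinning.

**Corollary 6.** *Suppose that reconstruction is possible. Multiply $\theta$ by a factor of at least $1+\varepsilon$, keeping $\theta\le1$, or multiply the Poisson mean by $1+\varepsilon$. Then $J_n\ge\varepsilon^C$ for all $n$.*

*Proof.* If originally $\rho^2\le1-\varepsilon/4$, the bound held before the change, by part 1 of Lemma 4. Otherwise $\rho^2\ge1+\varepsilon/2$ after the change, and part 2 applies. ∎

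The next lemma trades a small additive error for a small change of $\theta$. It plays the role of sprinkling in percolation [22]. For a subspace $S\ni\mathbf 1$, let $S_0$ be its mean-zero part. A channel *lies in* $S$ if $\xi\in S$ almost surely.

**Lemma 7.** *Let $0<\theta\le1-2\varepsilon$. Suppose that $W$ and $W'$ lie in $S$, that $\Sigma(W)\ge\sigma I$ on $S_0$, and that $\operatorname{dist}(W,W')\le c\,\varepsilon^5\sigma$. Then*
$$\Lambda_\theta W\preccurlyeq_{\rm ln}\Lambda_{\theta+\varepsilon}W' .$$

*Proof.* Fix $p$ and $\Delta$. On $S_0$ we have $\Delta\cdot\xi=\langle f,\xi\rangle$ for some $f\in S_0$. If $f=0$ there is nothing to check, so scale $\Delta$ to make $\|f\|=1$. For both channels, $G_p(\Lambda_t\,\cdot)[\Delta]$ is the mean of
$$g_t(\xi)=\frac{t^2\langle f,\xi\rangle^2}{1+t\,p\cdot\xi}. \tag{3}$$

Let $t=\theta+\varepsilon$. Since $g_t/t$ increases with $t$, we have $g_\theta\le(1-\varepsilon)g_t$. The denominator in (3) lies between $\varepsilon$ and $C$. Hence $\mathbb E_Wg_t\ge c\varepsilon^2\sigma$, and $g_t$ is $C\varepsilon^{-2}$-Lipschitz. Therefore
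$$\mathbb E_{W'}g_t\ \ge\ \mathbb E_Wg_t-C\varepsilon^{-2}\operatorname{dist}(W,W')\ \ge\ (1-\varepsilon)\mathbb E_Wg_t\ \ge\ \mathbb E_Wg_\theta .$$
Now apply part 3 of Lemma 5. ∎

The less noisy order is essential here. The lemma fails for degradation, because $W$ may have rare, very informative outputs that $W'$ lacks.

## IV. High-Level Description of the Algorithms

We use two functions, which are specified in Section V. The function $\texttt{upgrade}(U,\delta)$ returns a small channel that is upgraded with respect to $\Phi_\theta U$ and lies within distance $\delta$ of it. The function $\texttt{merge}(W,h)$ returns a small channel that is degraded with respect to $W$ and lies within distance $h$ of it.

Algorithm A tests one value of $\theta$. Its constant $C_1$ is that of Lemma 4, and $C_2$ is that of Proposition 11 below.

> **Algorithm A: upgrading test**
>
> *Input:* $\varepsilon$ and $\theta\in[\varepsilon,1-3\varepsilon]$.
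>
> 1. If $\rho^2>1-\varepsilon$, return HIGH.
> 2. Set $\eta=\varepsilon^{C_1}$, $\delta=(\varepsilon\eta)^{C_2}$, $T=\lceil1/\delta\rceil$ and $U_0=\mathrm{Id}$.
> 3. For $n=0,\dots,T-1$, set $U_{n+1}=\texttt{upgrade}(U_n,\delta)$.
> 4. Return LOW if $J(U_T)<\eta$, and HIGH otherwise.

Algorithm B designs a decoder.

> **Algorithm B: degrading design**
>
> *Input:* $\theta$, a channel $Q$ and a resolution $h$.
>
> 1. Set $V_0=\texttt{merge}(Q,h)$.
> 2. For $n=0,1,\dots$, set $V_{n+1}=\texttt{merge}(\Phi_\theta V_n,h)$.

Each leaf passes its symbol through $V_0$. A vertex at height $n+1$ applies the merging map to its children's messages. The channel from a vertex at height $n$ to its message is then exactly $V_n$.

**Proposition 8.** *If Algorithm A returns LOW, reconstruction is impossible at $\theta$.*

*Proof.* By induction and Lemma 5, $W_n\preccurlyeq U_n$. Thus $J(W_T)<\eta$, and part 1 of Lemma 4 applies. ∎

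The main task, carried out in Section VI, is to show that the answer HIGH is also reliable.

## V. Quantizing Functions

### A. Degrading

Partition the simplex into at most $(C/h)^{q-1}$ cells of diameter at most $h$. The channel $\texttt{merge}(W,h)$ reports the cell containing $\xi$. This replaces $\xi$ by its conditional mean in that cell. So the result is degraded, is within distance $h$ of $W$, and lies in every subspace in which $W$ lies.

### B. Upgrading

We first reduce the alphabet of a finite channel. More economical upgrading rules are known [15], [23], but a simple one is enough here.

Let $1/h$ be an integer. For each output $y$, let $w_y=W(y|\cdot)$ and $m_y=\max_xw_y(x)$. Round each coordinate of $w_y/m_y$ down to a multiple of $h$, obtaining $g_y$. For each grid vector $g$, round $\sum_{y:g_y=g}m_y$ down to a multiple $\alpha_g$ of $h^{q+1}$.

The new channel has one output with likelihood vector $\alpha_gg$ for each $g$. The remaining probability under input $x$ goes to an output that reveals $x$. Call this operation *splitting*.

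Each $w_y$ has been written as a multiple of $g_y$ plus nonnegative multiples of the coordinate vectors. Only proportional vectors have then been combined. Hence the new channel is upgraded. Since $\sum_ym_y\le q$, the revealed probability is at most $Ch$, and by Lemma 5 so is the distance. There are at most $(2/h)^q+q$ outputs, and all entries have $O(\log(1/h))$ bits.

**Lemma 9.** *For a fixed model, $\texttt{upgrade}(U,\delta)$ can be computed in time polynomial in $1/\delta$ and in the descriptions of $U$ and $\theta$. Its output has description length polynomial in $1/\delta$.*

*Proof.* Compute the channel of one brood exactly. Combine $j=1,\dots,n_{\max}$ broods, one at a time, and split after each combination.

Mix the results, including the useless channel for $j=0$, with rational weights at most $\mathbb P(N=j)$. Give the remaining weight to $\mathrm{Id}$, and split once more. With $n_{\max}=O(\log(1/\delta))$, the remaining weight can be made at most $c\delta$.

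Every step is an upgrade. By Lemma 5, the splittings contribute at most $C^{\,n_{\max}+1}h$ to the distance. So some $h\ge\delta^C$ suffices. ∎

## VI. Analysis

We show that an approximate fixed point at $\theta$ yields an exact proof of reconstruction at $\theta+\varepsilon$. Lemma 7 would do this at once if the covariance were bounded below. However, the recursion may preserve some information about the root while losing the rest. We therefore restrict the channel to a subspace that the recursion preserves exactly.

Let $n_1$ be the largest value of $N$, or $n_1=q$ in the Poisson case. Put $D=rn_1$, and define a linear map by
$$B_*(f_1\otimes\dots\otimes f_D)(x)=\mathbb E\Big[\prod_{i=1}^Df_i(x_i)\ \Big|\ x,\ N=n_1\Big].$$
Call $S\ni\mathbf 1$ *invariant* if $B_*(S^{\otimes D})\subseteq S$. The whole space is invariant.

If $S$ is invariant and $W$ lies in $S$, then $\Phi_\theta W$ lies in $S$. For $N\le n_1$ this follows from (2), by padding with constant functions. For Poisson $N$, let $S'\ni\mathbf 1$ be the span of the functions that one brood produces from $S$. The spans of $j$-fold products from $S'$ increase with $j$ and are constant for $j\ge q$. This covers $N>n_1$.

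We use Łojasiewicz's inequality [24, Cor. 2.6.7]:

> If $f$ and $g$ are continuous semialgebraic functions on a compact semialgebraic set, and $g$ vanishes wherever $f$ does, then $|g|^a\le C|f|$ for some integer $a\ge1$ and some constant $C$.

Apply it to the set of orthogonal projections $P$ with $P\mathbf 1=\mathbf 1$. It shows that each such $P$ is close to a projection $P'$ onto an invariant subspace:
$$\|P-P'\|^a\le C\,\big\|(I-P)B_*P^{\otimes D}\big\|. \tag{4}$$

**Lemma 10.** *Let $\theta\in[\varepsilon,1-2\varepsilon]$. Suppose that $J(W)\ge\eta$ and $\operatorname{dist}(\Phi_\theta W,W)\le(\varepsilon\eta)^C$. Then there are an invariant subspace $S$ with $S_0\ne0$ and a channel $Q$ lying in $S$ such that $\Sigma(Q)$ and $\Sigma(\Phi_\theta Q)$ are at least $(\varepsilon\eta)^CI$ on $S_0$, and*
$$\Lambda_\theta Q\preccurlyeq_{\rm ln}\Lambda_{\theta+\varepsilon}\Phi_\theta Q. \tag{5}$$
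*Moreover, reconstruction is possible at $\theta+\varepsilon$.*

*Proof.* We first find a gap in the spectrum of $\Sigma(W)$. Let $s_1^2\ge\dots\ge s_{q-1}^2$ be its eigenvalues, and put $s_q=0$. For a constant $K$ to be chosen, define
$$\gamma_0=\frac{\varepsilon\eta}{2q},\qquad\gamma_j=\gamma_{j-1}^K .$$
Then $s_1\ge\gamma_0$. Let $k\ge1$ be the least index with $s_{k+1}<\gamma_k$, and put $\gamma=\gamma_{k-1}$. Thus
$$s_k\ge\gamma,\qquad s_{k+1}<\gamma^K,\qquad\gamma\le\varepsilon .$$
Take the exponent in the hypothesis so large that $\operatorname{dist}(\Phi_\theta W,W)\le\gamma_{q-1}\le\gamma^K$. Let $P$ project onto the span of $\mathbf 1$ and the top $k$ eigenvectors.

Next we show that the range of $P$ is nearly invariant. The mean of $\|(I-P)\xi\|$ is at most $C\gamma^K$ under $W$, and hence also under $\Phi_\theta W$. Keep only the event $N=n_1$ in (1) and (2). This gives
$$\mathbb E\,\Big\|(I-P)B_*\bigotimes_{i=1}^D(\mathbf 1+\theta\xi_i)\Big\|\le C\gamma^K. \tag{6}$$

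Let $f$ be a unit vector in the range of $P$, with mean-zero part $f_0$. Define
$$b_f(\xi)=\langle f,\mathbf 1\rangle+\theta^{-1}\langle\Sigma(W)^{-1}f_0,\xi\rangle,$$
where the inverse is taken on the top $k$ eigenvectors. Then $|b_f|\le C\gamma^{-3}$ and
$$\mathbb E\big[b_f(\xi)(\mathbf 1+\theta\xi)\big]=f .$$
Multiply the vector in (6) by $\prod_ib_{f_i}(\xi_i)$ and take expectations. By independence,
$$\|(I-P)B_*(f_1\otimes\dots\otimes f_D)\|\le C\gamma^{K-3D}$$
for all unit vectors $f_i$ in the range of $P$. By (4), there is an invariant subspace $S$ whose projection $P'$ satisfies
$$\|P-P'\|\le C\gamma^{(K-3D)/a}.$$

We now move $W$ into $S$. With $\ell$ drawn from $W$, put
$$\tau=\mathbb E\|\ell-P'\ell\|_\infty,\qquad L=\frac{P'\ell+\|\ell-P'\ell\|_\infty\mathbf 1}{1+\tau}.$$
Then $L\ge0$, $\mathbb EL=\mathbf 1$ and $L\in S$. So $L$ defines a channel $Q$ lying in $S$, and $\Phi_\theta Q$ lies in $S$ as well. We have $\tau\le C\gamma^{(K-3D)/a}$. By Lemma 5, the three channels $W$, $Q$ and $\Phi_\theta Q$ are within distance $C\gamma^{(K-3D)/a}$ of one another.

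Choose $K$ so large that this distance and $\|P-P'\|$ are at most $c\gamma^7$. Then $P$ and $P'$ have equal rank, so $S_0\neq0$. For a unit vector $f\in S_0$,
$$\langle f,\Sigma(W)f\rangle\ge\gamma^2\|Pf\|^2\ge\tfrac34\gamma^2 .$$
Hence $\Sigma(Q)$ and $\Sigma(\Phi_\theta Q)$ are at least $\frac12\gamma^2I$ on $S_0$. Since $\gamma\ge\gamma_{q-1}$, this is the stated bound. Since $\gamma\le\varepsilon$, Lemma 7 gives (5).

Finally, let $W_n'=\Phi_{\theta+\varepsilon}^{\,n}(\mathrm{Id})$. We claim that $\Lambda_\theta Q\preccurlyeq_{\rm ln}\Lambda_{\theta+\varepsilon}W'_n$ for all $n$. This holds for $n=0$, because $Q\preccurlyeq\mathrm{Id}$. If it holds for $n$, applying $\mathcal B$ gives $\Phi_\theta Q\preccurlyeq_{\rm ln}W'_{n+1}$. Then (5) gives the claim for $n+1$. Thus $J(W'_n)\ge\theta^2J(Q)>0$ for all $n$. ∎

The channels computed by Algorithm A need not decrease in either order. To find an approximate fixed point, we compare them with a sequence that does decrease.

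**Proposition 11.** *Let $\theta\in[\varepsilon,1-3\varepsilon]$, $\delta\le(\varepsilon\eta)^C$ and $T\ge(\varepsilon\eta)^{-C}$. Suppose that*
$$U_0=\mathrm{Id},\qquad\operatorname{dist}(U_{n+1},\Phi_\theta U_n)\le\delta\quad(n<T),\qquad J(U_T)\ge\eta .$$
*Then reconstruction is possible at $\theta+2\varepsilon$.*

*Proof.* Let $R_\kappa W$ be the channel that reveals its input with probability $\kappa$ and otherwise acts as $W$. Then
$$W\preccurlyeq R_\kappa W,\qquad\Sigma(R_\kappa W)\ge\kappa I,\qquad\operatorname{dist}(R_\kappa W,W)\le C\kappa .$$
Define $X_0=\mathrm{Id}$ and $X_{n+1}=R_\kappa\Phi_{\theta+\varepsilon}X_n$. By induction, $X_{n+1}\preccurlyeq X_n$.

Assume that $\delta\le c\varepsilon^5\kappa$. We claim that
$$\Lambda_\theta U_n\preccurlyeq_{\rm ln}\Lambda_{\theta+\varepsilon}X_n. \tag{7}$$
This is clear for $n=0$. If it holds for $n$, then $R_\kappa\Phi_\theta U_n\preccurlyeq_{\rm ln}X_{n+1}$. Lemma 7, applied in the whole space with $\sigma=\kappa$, gives the middle step of
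$$\Lambda_\theta U_{n+1}\preccurlyeq\Lambda_\theta R_\kappa U_{n+1}\preccurlyeq_{\rm ln}\Lambda_{\theta+\varepsilon}R_\kappa\Phi_\theta U_n\preccurlyeq_{\rm ln}\Lambda_{\theta+\varepsilon}X_{n+1}.$$
This proves (7).

It follows that $J(X_n)\ge J(X_T)\ge\varepsilon^2\eta$ for $n\le T$. Some $n<T$ has $J(X_n)-J(X_{n+1})\le q/T$. For this $n$, Lemma 5 gives
$$\operatorname{dist}(\Phi_{\theta+\varepsilon}X_n,X_n)\le C\kappa+\sqrt{q/T}.$$
Choose $\kappa$ and $1/T$ to be sufficiently high powers of $\varepsilon\eta$, and then choose $\delta$ accordingly. Lemma 10 now applies to $X_n$, with $\theta+\varepsilon$ in place of $\theta$ and $\varepsilon^2\eta$ in place of $\eta$. ∎

*Proof of Theorem 1.* If Algorithm A returns LOW, then $\theta^*\ge\theta$ by Proposition 8. If it returns HIGH, then $\theta^*\le\theta+2\varepsilon$. In step 1 this follows from Lemma 4, because $\rho>1$ at $\theta+2\varepsilon$. In step 4 it follows from Proposition 11.

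Run the algorithm at $\theta=\varepsilon,2\varepsilon,\dots$, up to $1-3\varepsilon$. Let $\theta_0$ be the largest value answered LOW, or $0$ if there is none. Then
$$\theta_0\le\theta^*\le\theta_0+4\varepsilon .$$
Replacing $\varepsilon$ by $\varepsilon/4$ gives the stated accuracy. The running time is polynomial by Lemma 9. Step 1 only compares a rational number with a fixed algebraic number.

It remains to obtain the constants from the model. All except those in (4) come from explicit estimates. For given integers $a$ and $C$, the assertion (4) is a first-order sentence over the reals with rational coefficients. It is therefore decidable [25], and a search finds a valid pair. This search does not depend on $\varepsilon$. ∎

*Proof of Theorem 2.* 1) Put $e=\varepsilon/4$ and $\theta_1=\theta^*-3e$. By monotonicity, it suffices to bound $J_n(\theta_1)$.

By part 2 of Lemma 4, $\rho\le1$ at $\theta^*$ if $\theta^*<1$. If $\theta^*=1$, the same holds by continuity of $\rho$. Hence $\rho^2\le1-e$ at $\theta_1$. Let $\eta=e^C$ be the bound required in part 1 of that lemma.

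Reconstruction is impossible at $\theta_1+2e$. So Proposition 11, applied to the exact recursion, gives $J_T(\theta_1)<\eta$ for some $T\le\varepsilon^{-C}$. Lemma 4 then gives $J_{T+n}(\theta_1)\le\exp(-\varepsilon^Cn)$. Together with $J_n\le q$, this proves the claim after $C$ is increased.

2) Put $e=\varepsilon/8$ and $\theta_1=\theta^*+2e$. By Corollary 6, $J_n(\theta_1)\ge e^C$ for all $n$. By part 1 of Lemma 5, the distance between consecutive channels of the exact recursion tends to zero. So Lemma 10 supplies $S$ and $Q$, with parameters $\theta_1$ and $e$ and with covariance bound $\sigma\ge\varepsilon^C$.

Run Algorithm B from $Q$ with $h=ce^5\sigma$. Every $V_n$ lies in $S$ and has at most $\varepsilon^{-C}$ outputs. We claim that
$$\Lambda_{\theta_1}Q\preccurlyeq_{\rm ln}\Lambda_\theta V_n .$$
For $n=0$, this follows from Lemma 7. Suppose that it holds for $n$, and put $Y=\Phi_\theta V_n$. Then $\Phi_{\theta_1}Q\preccurlyeq_{\rm ln}Y$, so $\Sigma(Y)\ge\sigma I$ on $S_0$. By (5) and Lemma 7,
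$$\Lambda_{\theta_1}Q\preccurlyeq_{\rm ln}\Lambda_{\theta_1+e}Y\preccurlyeq_{\rm ln}\Lambda_{\theta_1+2e}V_{n+1}\preccurlyeq\Lambda_\theta V_{n+1}.$$
This proves the claim. Hence $J(V_n)\ge\theta_1^2J(Q)\ge\varepsilon^C$ for all $n$. ∎

## VII. Thresholds in the Degree

In this section $r=1$, $\lambda>0$, and $N$ is Poisson with mean $\mu$. Let $\mu^*(\theta)$ be the critical mean. Extinction of the tree and Lemma 4 give
$$1\le\mu^*(\theta)\le(\theta\lambda)^{-2}.$$

Erasing each child's observation with probability $\varepsilon$ is equivalent to replacing $\mu$ by $(1-\varepsilon)\mu$. Such an erasure multiplies every $G_p$ by $1-\varepsilon$. This lets us exchange noise for degree.

**Lemma 12.** *For a fixed $M$ and rational $\theta\in[1/2,1)$, the value $\mu^*(\theta)$ can be computed within $\varepsilon$ in time polynomial in $1/\varepsilon$, $1/(1-\theta)$ and the length of $\theta$.*

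*Proof.* In (3), the derivative of $\log g_t$ with respect to $\log t$ is at most $2/(1-t)$. Put
$$t^-=t-\tfrac12t(1-t)\varepsilon .$$
Bernoulli's inequality gives $g_{t^-}\ge(1-\varepsilon)g_t$. So $\Lambda_{t^-}W$ is less noisy than $\Lambda_tW$ followed by an erasure of probability $\varepsilon$. By induction on the depth,
$$\text{reconstruction at }\big(t,(1-\varepsilon)\mu\big)\ \Longrightarrow\ \text{reconstruction at }(t^-,\mu). \tag{8}$$

For a trial value $\mu$, use Theorem 1 to estimate $\theta^*$ within $e=\theta(1-\theta)\varepsilon/4$.

- If the estimate is at least $\theta$, there is no reconstruction at $(\theta^-,\mu)$. By (8), $\mu^*(\theta)\ge(1-\varepsilon)\mu$.
- Otherwise there is reconstruction at $(\theta+e,\mu)$. Since $(\theta+e)^-\le\theta$, (8) gives $\mu^*(\theta)\le\mu/(1-\varepsilon)$.

Try $O(1/\varepsilon)$ values of $\mu$ in $[1,4\lambda^{-2}]$, and rescale $\varepsilon$. The constants in Theorem 1 are uniform on this interval. ∎

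For colorings at $\theta=1$, we must show that a very small amount of noise hardly moves the threshold. The obstacle is that an observation can almost rule out a color. We show that, below the freezing threshold, such observations are rare enough.

By Lemma 5, the channels $W_n$ converge to a fixed point $W$ of $\Phi_1$. Let $\omega=\ell/q$ be its posterior vector, and put
$$H=-\log\big(1-\max_x\omega_x\big).$$
The *freezing threshold* [26] is
$$\mu_f=\min_{y>0}\frac{(q-1)y}{(1-e^{-y})^{q-1}} .$$
For $\mu>\mu_f$, the leaves determine the root with probability bounded away from zero, so $\mu^*(1)\le\mu_f$. This fact and the next lemma are proved in Appendix B.

**Lemma 13.** *If $q\ge3$ and $\mu<\mu_f$, then $\mathbb E\,e^{\alpha H}<\infty$ for every $\alpha$.*

*Proof of Theorem 3.* (i) Let $\Pi$ be the matrix whose rows all equal the stationary distribution. A positive matrix can be written as $\theta M'+(1-\theta)\Pi$, with $M'$ stochastic and rational $\theta\in[1/2,1)$. Apply Lemma 12 to $M'$.

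(ii) Write $\mu^*=\mu^*(1)$. If $\mu^*=\mu_f$, we need only minimize an explicit function. Otherwise fix $\mu_1\in(\mu^*,\mu_f)$, and let $\varepsilon$ be so small that
$$\mu=(1+\varepsilon)^2\mu^*\le\mu_1 .$$
Let $W$ be the limit channel at this $\mu$. Corollary 6 gives $J(W)\ge\varepsilon^C$. By color symmetry, $\Sigma(W)$ is $J(W)/(q-1)$ times the identity.

We also have $\mathbb Ee^{2H}\le C$, uniformly in $\varepsilon$. Indeed, for $s>0$ the function $\sum_x(1-\omega_x+s)^{-2}$ is continuous and convex. Its mean increases with $\mu$ at each depth, by degradation, and hence also in the limit. Let $s\downarrow0$ and apply Lemma 13 at $\mu_1$.

Now compare the channels from a parent through one child, with and without noise. For a parent prior $p$ and a perturbation $\Delta$, their quadratic forms are
$$G_{pM}(\Lambda_\theta W)[\Delta M]\qquad\text{and}\qquad G:=G_{pM}(W)[\Delta M].$$
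Scale $\Delta$ so that $\Delta M\cdot\xi=\langle f,\xi\rangle$ for a mean-zero unit vector $f$.

The prior $(pM)(x)=(1-p(x))/(q-1)$ has at most one coordinate below $1/(2(q-1))$. So $u=pM\cdot\ell$ satisfies $\frac12e^{-H}\le u\le q$. Hence $G\ge\varepsilon^C$. Moreover,
$$G_{pM}(\Lambda_\theta W)[\Delta M]=\theta^2\,\mathbb E\frac{\langle f,\xi\rangle^2}{1-\theta+\theta u}\ \ge\ \theta^2\Big(G-4q(1-\theta)\,\mathbb Ee^{2H}\Big).$$
For $\theta=1-\varepsilon^{C'}$ with $C'$ large, the right side is at least $(1-\varepsilon)G$.

Thus the child with noise $\theta$ is less noisy than the noiseless child erased with probability $\varepsilon$. Combine a Poisson number of children, with mean $\mu/(1-\varepsilon)$. The recursion with this mean and parameter $\theta$ maps $W$ to a channel less noisy than $W$. By induction from $W\preccurlyeq\mathrm{Id}$, reconstruction is possible at these parameters. Therefore
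$$\mu^*\le\mu^*(\theta)\le\frac{(1+\varepsilon)^2}{1-\varepsilon}\,\mu^* .$$
Lemma 12 computes $\mu^*(\theta)$ in time polynomial in $1/\varepsilon$. ∎

## Appendix A: Proof of Lemma 4

1) Write $J=J(W)$ and $\Sigma=\Sigma(W)$. Expand the product in (2) over subsets of the children. Given $N$, the terms are orthogonal, because the $\xi_i$ are independent with mean zero.

The empty set contributes $\mathbf 1$. A singleton contributes $\theta M\xi_i$, which has $\pi$-mean zero. A set of size $j$ contributes a term of second moment at most $(CJ)^j$. Since $N$ has all exponential moments,
$$\mathbb E\,(L-\bar L\mathbf 1)^{\otimes2}=d\theta^2M\Sigma M^*+O(J^2),\qquad\mathbb E(\bar L-1)^2=O(J^2).$$

By (1), $\Sigma(\Phi_\theta W)=\mathbb E[(L-\bar L\mathbf 1)^{\otimes2}/\bar L]$. Since $\|L-\bar L\mathbf 1\|\le C\bar L$, removing the denominator changes this by at most
$$C\,\mathbb E\big[\|L-\bar L\mathbf 1\|\,|\bar L-1|\big]\le CJ^{3/2}.$$
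Let $A=\sqrt d\,\theta M$, acting on mean-zero functions. We have shown that
$$\Sigma(\Phi_\theta W)=A\Sigma A^*+O(J^{3/2}).$$

The matrix $A$ has bounded norm and spectral radius $\rho\le1-\varepsilon/2$. By Schur triangularization,
$$F=\sum_{k\ge0}(A^*)^kA^k\qquad\text{satisfies}\qquad\|F\|\le C\varepsilon^{-2q}.$$
Put $\mathcal L(W)=\operatorname{Tr}F\Sigma(W)$, so that $J\le\mathcal L\le\|F\|J$. Since $A^*FA=F-I$,
$$\mathcal L(\Phi_\theta W)\le\mathcal L(W)-J+C\|F\|J^{3/2}.$$
If $\mathcal L(W)\le(2C\|F\|)^{-2}$, the right side is at most $\big(1-1/(2\|F\|)\big)\mathcal L(W)$. The condition then persists, and iteration proves the claim.

2) Let $u$ be a complex mean-zero unit eigenfunction of $M$, with eigenvalue $\lambda_0$ of modulus $\lambda$. Let $x_o$ be the root symbol. Then
$$Z_n=(d\theta\lambda_0)^{-n}\sum_{v\text{ at depth }n}u(x_v)$$
is a martingale with $Z_0=u(x_o)$. The vertices at depth $n$ branch conditionally independently, and their expected number is $d^n$. So the next increment has second moment at most $C\rho^{-2n}$. Hence $\mathbb E|Z_n|^2\le C/\varepsilon$.

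Also $\mathbb E[Z_n\overline{u(x_o)}]=1$. The posterior mean of $u(x_o)$ has second moment at most $J_n$. The Cauchy–Schwarz inequality gives $1\le CJ_n/\varepsilon$. ∎

## Appendix B: Proof of Lemma 13

Given root color $a$, the posteriors $\omega^i$ of the children form a Poisson process of intensity
$$\mu\,\frac{q}{q-1}\,(1-\omega_a)\,W(d\omega)\ \le\ 2\mu\,W(d\omega).$$
The root posterior is proportional to $\prod_i(1-\omega^i_x)$.

The root is determined exactly when each other color is the determined color of some child. So the probability $f$ of being determined evolves by
$$f\mapsto\big(1-e^{-\mu f/(q-1)}\big)^{q-1}.$$
For $\mu>\mu_f$, this increasing map has a positive fixed point, and its iterates from $f=1$ stay above that point. For $\mu<\mu_f$, its only fixed point is $0$. Since $W=\Phi_1W$, in that case $H<\infty$ almost surely.

Condition on root color $a$, and suppose that $\omega_a>1/2$. For every $b\ne a$,
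$$e^{-H}\ge\omega_b\ge\tfrac12\prod_i(1-\omega_b^i).$$
Hence $H\le(N+1)\log2+Z_b$, where $Z_b$ is the sum of $H(\omega^i)$ over the children with $\omega^i_b>1/2$.

For different $b$ these sums use disjoint regions of the Poisson process, so they are independent. Each is stochastically dominated by $Z$, the sum of a Poisson$(2\mu)$ number of independent copies of $H$. On $\{\omega_a>1/2\}$, the law $W$ is at most $2/q$ times the law conditioned on root color $a$. Use two colors other than $a$, and sum over $a$. For $t>\log2$, this gives
$$\mathbb P(H>t)\le2\,\mathbb P\big((N+1)\log2>t/4\big)+2\,\mathbb P(Z>3t/4)^2. \tag{9}$$

We first obtain one exponential moment. For $\alpha>0$, let
$$\psi(R)=\mathbb Ee^{\alpha\min(H,R)}-1=\int_0^R\alpha e^{\alpha t}\,\mathbb P(H>t)\,dt .$$
Suppose that $\psi(R)\le1$. Then $\mathbb Ee^{\alpha\min(Z,R)}\le K:=e^{2\mu}$, so $\mathbb P(Z>s)\le Ke^{-\alpha s}$ for $s<R$. Fix $t_0>\log2$. For $t_0\le t\le R$,
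$$\mathbb P(Z>3t/4)^2\le\mathbb P(Z>3t_0/4)^{1/3}K^{5/3}e^{-5\alpha t/4}.$$
Substituting in (9),
$$\psi(R)\le(e^{\alpha t_0}-1)+2\int_0^\infty\!\alpha e^{\alpha t}\,\mathbb P\big((N+1)\log2>t/4\big)\,dt+8K^{5/3}\,\mathbb P(Z>3t_0/4)^{1/3}.$$

Since $Z$ is finite almost surely, we can choose $t_0$ so that the last term is at most $1/4$. Then choose $\alpha$ so that the first two terms sum to at most $1/4$. With these choices, $\psi(R)\le1$ implies $\psi(R)\le1/2$. The function $\psi$ is continuous and $\psi(0)=0$, so $\psi\le1/2$ everywhere. Thus $\mathbb Ee^{\alpha H}<\infty$.

Finally, $\mathbb Ee^{\alpha H}<\infty$ implies $\mathbb Ee^{\alpha Z}<\infty$. By (9), $\mathbb P(H>t)=O(e^{-3\alpha t/2})$, so $\mathbb Ee^{5\alpha H/4}<\infty$. Repeating this step gives every exponential moment. ∎
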